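\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{thm3}{Theorem 3}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\Or}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\MM}{\mathcal M}
\newcommand{\m}{\mathfrak m}
\newcommand{\vv}{\mathbf v}
\newcommand{\dd}{\mathbf d}
\newcommand{\oh}{\mathsf h}
\newcommand{\ope}{\mathsf e}
\newcommand{\oF}{\mathsf F}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
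\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dR}{\operatorname{dR}}
\newcommand{\Be}{\operatorname{Betti}}
\newcommand{\mg}{\operatorname{mg}}
\newcommand{\im}{\operatorname{Im}}

\numberwithin{equation}{subsection}

\begin{document}

\title[Periods and quasi-periods of Hilbert modular forms]{Factorization of periods and quasi-periods for Hilbert modular forms of weight two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that the Hodge-de Rham structure of a Hilbert modular form of parallel weight two, on the Hilbert modular variety or on a quaternionic Shimura variety of any dimension, is the tensor product of the rank two structures that the form defines on Shimura curves. The whole period matrix, quasi-periods included, is therefore a Kronecker product of period matrices coming from abelian varieties, as predicted by conjectures of Oda and Yoshida. We work over $\Qb$, with forms of trivial central character and without complex multiplication. The de Rham structure factors even when the form occurs on no Shimura curve. As an application, de Rham-Betti classes of every codimension are Hodge classes on a large class of products of Shimura varieties.
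\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
This paper determines the complete period matrix of a Hilbert modular form of parallel weight two on the quaternionic Shimura varieties where the form occurs. Let $K$ be a totally real field of degree $d\geq2$, with set of real places $\Sigma$. Let $\Pi$ be a cuspidal automorphic representation of $\PGL_2(\A_K)$ whose archimedean components are discrete series of weight two. For a quaternion algebra $B$ over $K$, let $S(B)\subset\Sigma$ be the set of real places where $B$ is split. We call $B$ \emph{admissible} if $S(B)\neq\emptyset$ and $\Pi$ has a Jacquet-Langlands transfer to $B^\times$. In that case $\Pi$ cuts out a space $H(\Pi,B)$ of dimension $2^{|S(B)|}$ in the middle cohomology of the Shimura variety of $B^\times/K^\times$. This space has a Hodge decomposition and two $\Qb$-structures, one from singular cohomology and one from algebraic de Rham cohomology. Precise definitions are in Section~\ref{sec:hdr}. We prove the following.

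\begin{thm1} Suppose that $\Pi$ has no complex multiplication, and that either $d$ is odd or $\Pi$ is square-integrable at some finite place. For each $w\in\Sigma$, let $B_w$ be an admissible algebra with $S(B_w)=\{w\}$. Then for every admissible $B$, including $B=M_2(K)$, there is an isomorphism
\[ H(\Pi,B)\cong\bigotimes_{w\in S(B)}H(\Pi,B_w) \]
that respects the Betti structures, the de Rham structures and the Hodge decompositions.
\end{thm1}

The second hypothesis is exactly the condition for the algebras $B_w$ to exist. Their Shimura varieties are curves, so the factors on the right come from abelian varieties. For instance, suppose that $\Pi$ corresponds to an elliptic curve $E$ over $K$. By Faltings' theorem, $H(\Pi,B_w)$ is then the first cohomology of $E\times_{K,w}\Qb$. Theorem~1 says that in suitable rational bases the period matrix of $H(\Pi,B)$ is
\[ \bigotimes_{w\in S(B)}\begin{pmatrix}\omega_{1,w}&\eta_{1,w}\\ \omega_{2,w}&\eta_{2,w}\end{pmatrix}, \]
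where $\omega_{i,w}$ and $\eta_{i,w}$ are the periods and quasi-periods of $E\times_{K,w}\Qb$.

The main difficulty is the de Rham structure. To treat it, we construct enough $\Qb$-rational endomorphisms of de Rham cohomology that act at a single real place $w$. The square of the Shimura variety is covered, component by component, by the Shimura variety of $\SO(B)$, and we embed the latter in a much larger orthogonal Shimura variety. There we use a complex that is de Rham in the directions other than $w$ and coherent in the direction $w$. A vanishing theorem shows that certain classes with poles along special cycles are determined by their polar parts, so they are defined over $\Qb$. We then compute their restrictions by unfolding theta integrals.

Several of the tools are borrowed. In the directions other than $w$ we use the forms of Kudla and Millson (\cite{km}). In the direction $w$ we use the kernel of Borcherds' meromorphic additive lift (\cite{borch1}, \S14). Enlarging the quadratic space, and testing a series against the linear relations among coefficients of modular forms, are also ideas of Borcherds (\cite{borch1}, \cite{borch2}; see \cite{bruinier} for totally real fields). Multiplying a non-holomorphic Hilbert modular form by a theta series to obtain a primitive is in the spirit of \cite{li}. For elliptic modular forms, the link between such primitives and quasi-periods is explained in \cite{candelori} and \cite{brown}.

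\subsection{Background and motivation}
The Galois representations in the cohomology of Shimura varieties attached to inner forms of one group are related by tensor operations, and Tate's conjecture predicts the same relations among motives. In \cite{guerberoff}, \S5.2, Guerberoff writes this prediction for unitary groups in $n$ variables. The motive of an automorphic representation should be a tensor product, over the real places, of exterior powers of motives of signature $(n-1,1)$. He observes in \S5.4 that the application to Deligne's conjecture needs only an isomorphism of Hodge-de Rham structures, in the sense of \cite{harrismotives}. For $n=2$ the adjoint groups are the groups $B^\times/K^\times$, and Theorem~1 establishes this isomorphism for them, over $\Qb$ and with constant coefficients.

In this case the prediction goes back to Oda for Hodge structures (\cite{oda1}, \cite{oda2}) and to Yoshida for motives (\cite{yoshida1}; its Hodge-de Rham form is spelled out in \cite{gartner}, \S3.1). It is also one of the motivations for the plectic conjectures (\cite{ns}). Its known consequences are mostly multiplicative relations between single numbers. Shimura conjectured that Petersson norms and periods of holomorphic forms factor over the real places (\cite{shimura83}, \cite{shimura88}). This was largely proved by Harris (\cite{harrisunitary}) and Yoshida (\cite{yoshida2}). See \cite{mr} and \cite{gm} for further results towards Oda's conjecture, and \cite{ghl} and \cite{lin} for Petersson norms on unitary groups. Ichino and Prasanna (\cite{ip}) compare two algebras with the same set $S(B)$ by means of a Hodge class. For a few Hilbert modular surfaces one knows explicit correspondences (see \cite{logan}). Apart from such examples, we know of no result in the literature that factors the quasi-periods.

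\subsection{The de Rham structure}
Harmonic forms identify $H(\Pi,B)$ with $M^{\otimes S(B)}$, where $M=\C\omega\oplus\C\overline\omega$ is the cohomology of the discrete series of weight two. Put $r=|S(B)|$. In the resulting basis, the de Rham structure is described by a triangular matrix with $3^r$ entries, indexed by pairs of nested subsets of $S(B)$. Petersson norms account for the $2^r$ diagonal entries. The other entries involve quasi-periods and are not expected to be values of $L$-functions. Our second theorem expresses all the entries, up to a common factor, through two numbers for each real place.

\begin{thm2} Suppose that $\Pi$ has no complex multiplication. There are vectors $\eta_w\in M$, for $w\in\Sigma$, such that for every admissible $B$
\[ H_{\dR}(\Pi,B)=t_B\cdot\bigotimes_{w\in S(B)}\left(\Qb\,\omega\oplus\Qb\,\eta_w\right) \]
for some $t_B\in\C^\times$.
\end{thm2}

There is no local hypothesis here. The theorem applies, for example, to forms of level one over fields of even degree, for which no abelian variety is known in general.

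Grothendieck's period conjecture implies that a rational Betti class which is also a de Rham class over $\Qb$ is a Hodge class (see \cite{ksv}). Theorem~1 brings this statement within the reach of W\"ustholz's analytic subgroup theorem.

\begin{thm3} Let $Z$ be a product of smooth Shimura varieties attached to groups $B^\times/K^\times$, where $K$ and $B$ may vary with the factor. Suppose that each $B$ is ramified at a finite place at which the level contains the units of the maximal order. Then every class in
\[ H^n_{\dR}(Z/\Qb)\cap(2\pi i)^jH^n(Z(\C),\Qb) \]
has Hodge type $(j,j)$. In particular this intersection is zero if $n\neq2j$.
\end{thm3}

Our results fall short of the motivic conjecture in several respects. We construct no algebraic cycle, and we do not prove compatibility with $\ell$-adic realizations. We extend scalars to $\Qb$ along one embedding of the Hecke field, so we say nothing about Galois equivariance. Finally, the method depends on the description of $\SO(B)$ in terms of $B^\times\times B^\times$, and it leaves the case $n\geq3$ of Guerberoff's prediction open.

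\subsection{Organization of the paper}
Section~\ref{sec:hdr} defines the structures $H(\Pi,B)$ and fixes normalizations. Section~\ref{sec:orth} takes place on the large orthogonal Shimura variety. It contains the vanishing theorem and the construction of rational classes with poles. In Section~\ref{sec:derham} we restrict these classes, compute the endomorphisms they define, and prove Theorem~2. Section~\ref{sec:relations} treats the Betti structure and completes the proofs of Theorems~1 and~3.

\subsection*{Notation and conventions}
We write $\Qb$ for the field of algebraic numbers in $\C$. All Shimura varieties and automorphic vector bundles are given their canonical models over $\Qb$ (\cite{milne}), and \emph{rational} means defined over $\Qb$. For $a,b\in\C^\times$, $a\sim b$ means $a/b\in\Qb$. The ad\`eles and finite ad\`eles of $K$ are $\A$ and $\A_f$, and $\Or$ is its ring of integers. The letter $\pi$ is the usual real number, and $L$-functions do not include archimedean factors. We say that $\Pi$ has no complex multiplication if $\Pi\not\cong\Pi\otimes\chi$ for all Hecke characters $\chi\neq1$. We assume this from now on.

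For $\tau=(\tau_v)_{v\in\Sigma}$ in a product of upper half planes and $\xi\in K$, we put $y=\im\tau$ and $q^\xi=\exp(2\pi i\sum_v\xi_v\tau_v)$. We write $\xi\gg0$ if $\xi$ is totally positive. A smooth form on a Shimura variety has \emph{moderate growth} if its lift to the group, and all right derivatives of the lift, are bounded by multiples of one power of a norm on the group. We call that power a growth exponent. The condition is empty on a compact variety.

\section{Hodge-de Rham structures for quaternion algebras}\label{sec:hdr}
In this section we recall the cohomological realizations of $\Pi$ and describe them in terms of harmonic forms. We fix an admissible algebra $B$, and put $S=S(B)$ and $r=|S|$.

\subsection{The Shimura varieties}
Let $G=B^\times/K^\times$, viewed as an algebraic group over $K$, and fix isomorphisms $B_v\cong M_2(\R)$ for $v\in S$. The Shimura variety of a small level $J$ is
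\[ Z_J=G(K)\backslash(\C-\R)^S\times G(\A_f)/J. \]
It has dimension $r$, and it is projective unless $B=M_2(K)$. Let $\Pi^B$ be the transfer of $\Pi$ to $G$, and fix a model of $\Pi^B_f$ over $\Qb$. We define
\[ H=H(\Pi,B)=\Hom_{G(\A_f)}\Big(\Pi^B_f,\varinjlim_JH^r(Z_J,\C)\Big). \]
Singular cohomology with coefficients in $\Qb$ and algebraic de Rham cohomology over $\Qb$ define the $\Qb$-structures $H_{\Be}$ and $H_{\dR}$.

Suppose that $B=M_2(K)$. Then Hecke operators split off the $\Pi_f$-parts of $H^r_c$ and $H^r$, and these parts are isomorphic (\cite{harder}). Moreover, the pairing between $H^*$ and $H^*_c$ may be computed by integrating forms of moderate growth against rapidly decreasing ones (\cite{borel}). We use these facts without further comment.

\subsection{Harmonic forms}\label{ssec:harm}
Let $\mathcal D$ be the discrete series of weight two of $\PGL_2(\R)$, let $\mathfrak p$ be the complexified tangent space of the upper half plane at $i$, and put $M=\Hom_{\SO(2)}(\mathfrak p,\mathcal D)$. The matrix $\diag(-1,1)$ induces an involution $\oF$ of $M$. Fix a nonzero $\omega\in M$ of type $(1,0)$, and put $\overline\omega=\oF\omega$. We define two more endomorphisms of $M$, and an alternating form, by
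\[ \oh\omega=\omega,\quad\oh\overline\omega=-\overline\omega,\qquad\ope\omega=0,\quad\ope\overline\omega=\omega,\qquad\langle\omega,\overline\omega\rangle=1. \]
Let $\dd_+,\dd_-\in\mathcal D$ be the values of $\omega,\overline\omega$ on the tangent vector of the curve $a\mapsto\diag(e^a,1)$. They are the vectors of weight $\pm2$. We normalize the invariant symmetric form on $\mathcal D$ by $(\dd_+,\dd_-)=1$. None of these choices depends on $B$.

Choose an isomorphism $\Pi^B\cong\mathcal D^{\otimes S}\otimes\Pi^B_f$. We scale it so that the bilinear Petersson pairing, taken with the probability measure on $G(K)\backslash G(\A)$, is the product of the forms on $\mathcal D$ with a rational form $(\,,)$ on $\Pi_f^B$. After ordering $S$, Matsushima's formula gives
\[ H=M^{\otimes S}. \]
We write $m\otimes\vv$ for the harmonic form attached to $m\in H$ and $\vv\in\Pi^B_f$. A subscript $w$ on an endomorphism of $M$ means that it acts on the factor $w$. The involutions $\oF_w$ come from diffeomorphisms of $Z_J$, so they preserve $H_{\Be}$.

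\subsection{Polarizations}\label{ssec:pol}
We also write $\langle\,,\rangle$ for the tensor power of the alternating form. The hyperbolic volume of $Z_J$ is a rational multiple of $\pi^r$. Therefore
\[ \int_{Z_J}(m\otimes\vv)\wedge(m'\otimes\vv')=c_J\,\pi^r\langle m,m'\rangle(\vv,\vv'),\qquad c_J\in\Qb^\times. \]
By Poincar\'e duality in the two cohomology theories,
\begin{equation}\label{pol} \langle H_{\dR},H_{\dR}\rangle=\Qb,\qquad\langle H_{\Be},H_{\Be}\rangle=\pi^{-r}\,\Qb. \end{equation}

\section{Classes with poles on orthogonal Shimura varieties}\label{sec:orth}
In this section we attach a rational cohomology class, with poles along special cycles, to each linear relation among the Fourier coefficients of certain Hilbert modular forms. The result is Proposition~\ref{rationalclass}. Here and in Section~\ref{sec:derham} we fix $w\in S$, and $u$ always denotes an element of $S-\{w\}$.

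\subsection{The groups}\label{ssec:groups}
Put $k=2d$ and $W=B\oplus K^{2k}$. We write $x=(x',x'')$ for a vector of $W$, and define
\[ Q(x)=\nrd(x')+\sum_i(x''_i)^2,\qquad(x,x)=2Q(x). \]
The signature is $(2k+2,2)$ at the places in $S$, and $Q$ is positive definite at the other real places. For $v\in S$, let $\D_v$ be the space of lines $\C z\subset W_v\otimes\C$ with $(z,z)=0$ and $(z,\overline z)<0$. Put $\D=\prod_{v\in S}\D_v$.

The group $\SO(B)$ consists of the pairs $(g_1,g_2)$ in $B^\times\times B^\times$ with equal norms, modulo the diagonal scalars, acting by $x'\mapsto g_1x'g_2^{-1}$. Let $X$ and $Y$ be the Shimura varieties of $\SO(W)$ and $\SO(B)$. For small and compatible levels we have rational morphisms
\[ X\xleftarrow{\ \iota\ }Y\xrightarrow{\ p\ }Z_J\times Z_J, \]
and $p$ is finite onto a union of connected components.

Let $\m\neq\Or$ be a nonzero ideal divisible by the primes at which $K/\Q$, $B$ or $\Pi$ ramifies. Use a maximal order to identify $B_v$ with $M_2(K_v)$ for $v\nmid\m$. Choose rational vectors $\vv,\vv'\in\Pi_f^B$ that are spherical outside $\m$ and satisfy $(\vv,\vv')\neq0$. After replacing $\m$ by a power, we can find for each $v\mid\m$ a compact open subgroup $J_v\subset B_v^\times$ that fixes both vectors and has $\nrd(J_v)=1+\m\Or_v$. One ideal $\m$ can be used for any two admissible algebras. Let $\phi_B$ and $\phi$ be the characteristic functions of
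\[ \prod_{v\mid\m}J_v\times\prod_{v\nmid\m}M_2(\Or_v) \]
and of its product with $\widehat\Or^{2k}$. All levels are taken to fix $\phi$, $\vv$ and $\vv'$. Note that $\phi(0)=0$.

\subsection{A vanishing theorem}
For $v\in S$, the representation $W_v$ defines a flat bundle $\mathcal W_v$ on $X$, which contains the tautological line bundle $\LL_v$. The cotangent bundle is a direct sum $\bigoplus_{v\in S}\Omega^1_v$. The connection on $\mathcal W_w$ preserves $\LL_w$ in the directions $u\neq w$. We thus obtain a complex, defined over $\Qb$,
\[ \CC=\Big(\LL_w^2\otimes\textstyle\bigwedge^\bullet\bigoplus_u\Omega_u^1,\ \sum_u\partial_u\Big). \]
Its analytic hypercohomology on an open set is computed by the complex $A$ of smooth $\LL_w^2$-valued forms that contain no holomorphic differential in the direction $w$. The differential of $A$ is $D=\overline\partial_w+\sum_ud_u$. Let $A_{\mg}(X)\subset A(X)$ be the subcomplex of forms of moderate growth.

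\begin{prop}\label{vanishing} For $i\leq2r-1$, the natural maps
\[ \HH^i(X/\Qb,\CC)\otimes\C\longrightarrow H^i(A(X))\longleftarrow H^i(A_{\mg}(X)) \]
are isomorphisms of finite-dimensional spaces. These spaces vanish for $i=2r-2$.
\begin{proof} Suppose first that $S\neq\Sigma$. Then $X$ is projective, and the first assertion is GAGA. For the second, it suffices to show that $H^b(X,\LL_w^2\otimes\bigotimes_u\Omega_u^{a_u})=0$ whenever $b+\sum_ua_u\leq2r-2$. This group is a sum of spaces
\[ H^{b_w}(\mathfrak P_w,\mathsf K_w;\sigma_w\otimes\LL_w^2)\otimes\bigotimes_uH^{a_u,b_u}(\mathfrak g_u,\mathsf K_u;\sigma_u),\qquad\sum_{v\in S}b_v=b. \]
Here $\mathsf K_v=\SO(2k+2)\times\SO(2)$, $\mathfrak P_w$ is the parabolic subalgebra of the base point, and $\bigotimes_{v\in S}\sigma_v$ is an irreducible unitary representation occurring in $L^2$ of an irreducible lattice quotient of $\prod_{v\in S}\SO(2k+2,2)^0$.

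If one $\sigma_u$ is trivial, then all $\sigma_v$ are trivial. In this case the first factor vanishes. Indeed, $\mathsf K_w$ acts nontrivially on $\LL_w^2$, and $\bigwedge^{b_w}\C^{2k+2}$ has no $\SO(2k+2)$-invariants for $0<b_w<2k+2$. If no $\sigma_u$ is trivial, then a nonzero term has $a_u+b_u\geq2$ for every $u$, because $\SO(2k+2,2)$ has property (T). This forces $b_w=0$, so $\sigma_w$ is a unitary holomorphic representation of scalar weight $2$. But the nonzero weights of such representations are at least $k$ (\cite{wallach}), and $k>2$.

Now suppose that $S=\Sigma$, so that $r=d\geq2$. The boundary of the Baily-Borel compactification has codimension $c\geq d(2k+1)$. We use two facts about an automorphic vector bundle $\mathcal F$ on $X$. In degrees less than $c-1$, the cohomology of the canonical extension of $\mathcal F$ to a toroidal compactification equals the algebraic cohomology of $\mathcal F$ on $X$ (\cite{lan}, Theorem 2.5 and \S10), and this equals the analytic cohomology (\cite{hartshorne}, VI.2.1). In all degrees, the cohomology of the canonical extension is computed both by Dolbeault forms of moderate growth and by those whose coefficients are automorphic forms (\cite{su}, following \cite{harrisdeltabar}). Filtering $\CC$ by degree, we obtain the first assertion, and we may replace $A_{\mg}(X)$ by its automorphic subcomplex.

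By Franke's theorem (\cite{franke}, Theorem 14), the automorphic forms with a given generalized infinitesimal character have a finite filtration. Its graded pieces are sums of square-integrable representations and of summands of representations induced from proper parabolic subgroups $P$, with exponent in the closed positive chamber. The preceding argument applies to the square-integrable pieces. For an induced piece, fix a place $u\neq w$. Its $(\mathfrak g_u,\mathsf K_u)$-cohomology begins in degree at least the length of a Weyl element $\nu$ for which $-\nu\rho|_{\mathfrak a_P}$ is the real part of the exponent (\cite{bw}, III.3.3). As $P$ stabilizes an isotropic line or plane, one of the first two coordinates of $\nu\rho\in\R^{k+2}$ is $\leq0$. For each of the last $k$ coordinates, its sum or its difference with that coordinate is then negative. So $\nu$ has length at least $k>2r-2$, and the induced pieces do not contribute.
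\end{proof}
\end{prop}

\subsection{A family of differential forms}\label{ssec:forms}
Let $x\in W$ be nonzero and let $v\in S$. Then $s_{x,v}=(x,z)$ is a holomorphic section of $\LL_v^{-1}$ on $\D_v$. Put
\[ R=\frac{2|(x,z)|^2}{|(z,\overline z)|},\qquad t=2\pi y_vR. \]
Where $s_{x,v}\neq0$, we define
\[ \gamma_{x,u}=e^{-t}\,\partial\log R,\qquad\gamma_{x,w}=(1+t)e^{-t}\,s_{x,w}^{-2}. \]
In a holomorphic trivialization of $\LL_v$, the differences
\begin{equation}\label{polar} \gamma_{x,u}-\frac{ds_{x,u}}{s_{x,u}},\qquad\gamma_{x,w}-s_{x,w}^{-2} \end{equation}
extend smoothly to $\D_v$. Hence so do the forms
\[ \varphi_{x,v}=\overline\partial\gamma_{x,v}=D\gamma_{x,v},\qquad\psi_{x,v}=y_v\partial_{y_v}\gamma_{x,v}. \]
Explicitly, $\psi_{x,u}=-e^{-t}\partial t$ and $\psi_{x,w}=-t^2e^{-t}s_{x,w}^{-2}$. On $\D$ we put
\begin{align*} \varphi_x^w&=\bigwedge_u\varphi_{x,u},&\psi_x^w&=\sum_u\psi_{x,u}\wedge\bigwedge_{u'\neq u}\varphi_{x,u'},\\
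\varphi_x&=\varphi_{x,w}\wedge\varphi_x^w,&\psi_x&=\psi_{x,w}\wedge\varphi_x^w-\varphi_{x,w}\wedge\psi_x^w. \end{align*}
The form $\varphi_x=\varphi_x(y)$ is closed of degree $2r-1$. The form $\psi_x$ is a sum of $r$ terms, and $D$ sends the term containing $\psi_{x,v}$ to $y_v\partial_{y_v}\varphi_x$. Let $\D_x\subset\D$ be the common zero locus of the $s_{x,v}$. It is smooth of codimension $r$ if $Q(x)\gg0$, and empty otherwise. Outside $\D_x$, the integral
\[ \gamma_x=-\int_1^\infty\psi_x(ay)\,\frac{da}a \]
converges exponentially fast, and $D\gamma_x=\varphi_x$.

For $\xi\in K$, let $\varphi_\xi$ and $\gamma_\xi$ be the sums of $\phi(g^{-1}x)\varphi_x$ and $\phi(g^{-1}x)\gamma_x$ over the $x\in W$ with $Q(x)=\xi$. Here $g\in\SO(W)(\A_f)$ is the adelic variable on $X$. Then $\varphi_\xi$ is a form on $X$, and $\gamma_\xi$ is a primitive of $\varphi_\xi$ outside the special cycle $T_\xi$ formed by the images of the $\D_x$. Put
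\[ \Theta(\tau)=\sum_{\xi\in K}\varphi_\xi(y)\,q^\xi. \]

\begin{lemma}\label{modular} There is a congruence subgroup $\Gamma\subset\SL_2(K)$, independent of the level of $X$, under which $\Theta$ transforms with weight $\kappa$, where $\kappa_w=k$ and $\kappa_v=k+2$ for $v\neq w$.
\begin{proof} The function $\Theta$ is a theta series for the Weil representation, so we only need the weight of each archimedean component. At a definite place we have the Gaussian, of weight $k+2$. At $u$, the form $\varphi_{x,u}$ is a constant multiple of the Kudla-Millson form (\cite{kudla}, \S4), which has weight $k+2$ (\cite{km}). At $w$,
\[ \varphi_{x,w}=-(4\pi y_w)^2\,\frac{(x,\overline z)}{(z,\overline z)}\;\overline\partial\left(\frac{(x,\overline z)}{(z,\overline z)}\right)e^{-t}. \]
The first fraction is linear in the projection of $x$ to the negative plane of $z$. The next factor is linear in $x$ and vanishes for $x=z$ and $x=\overline z$, so it depends only on the positive projection. Their product is therefore harmonic of bidegree $(1,1)$. Its Siegel theta series has weight $k+2$ in $\tau_w$ and weight $2$ in $\overline\tau_w$. Multiplying by $y_w^2$ gives weight $k$.
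\end{proof}
\end{lemma}

Let $\mathcal E$ be the Fr\'echet space of closed forms in $A_{\mg}^{2r-1}(X)$ with a fixed growth exponent. We take the exponent so large that $\Theta$ is a smooth function of $\tau$ with values in $\mathcal E$.

\begin{lemma}\label{continuity} The class map $\mathcal E\to H^{2r-1}(A(X))$ is continuous. Let $\Lambda^0$ be a linear form on $A^{2r-2}_{\mg}(X)$ that vanishes on $DA_{\mg}(X)$ and is continuous for each growth exponent. Then there is a continuous linear form $\Lambda$ on $\mathcal E$ such that $\Lambda(D\beta)=\Lambda^0(\beta)$ whenever $\beta\in A_{\mg}(X)$ and $D\beta\in\mathcal E$.
\begin{proof} By Proposition~\ref{vanishing}, $\mathcal E_0=\mathcal E\cap DA_{\mg}(X)$ has a finite-dimensional complement $\mathcal E_1$, and $\Lambda$ is well defined on $\mathcal E_0$. Let $\mathcal B_n$ be the Fr\'echet space of forms $\beta$ of growth exponent $n$ with $D\beta\in\mathcal E$. The images of the maps $\mathcal B_n\oplus\mathcal E_1\to\mathcal E$ exhaust $\mathcal E$. By Baire's theorem and the open mapping theorem, one of these maps is surjective and open. Both assertions follow, taking $\Lambda=0$ on $\mathcal E_1$.
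\end{proof}
\end{lemma}

\subsection{Rationality}\label{ssec:rationality}
The pair $(\varphi_\xi,\gamma_\xi)$ defines an analytic cohomology class with supports in $T_\xi$. Only finitely many $\xi$ will be used at a time. For these we take the level of $X$ so small that two distinct vectors $x_1,x_2$ of norm $\xi$, occurring in the same orbit of the arithmetic group of a component, have disjoint $\D_{x_1}$ and $\D_{x_2}$. This is possible: if the two meet, then $Q(x_1-x_2)$ is nonzero with bounded conjugates, whereas a deep level makes it highly divisible.

\begin{lemma}\label{supports} The class of $(\varphi_\xi,\gamma_\xi)$ is in the image of $\HH^{2r-1}_{T_\xi}(X/\Qb,\CC)$.
\begin{proof} We may assume that $\xi\gg0$, and we may work on one component of $X$ with the orbit of one vector $x$. The image $T_x$ of $\D_x$ is a smooth rational subvariety, a component of a Shimura variety for $\SO(x^\perp)$. Since this group fixes $x$, the horizontal section of $\mathcal W_v|_{T_x}$ defined by $x$ is rational, by functoriality of canonical models (\cite{milne}, III.4--5). It extends uniquely to a horizontal section on the formal completion of $X$ along $T_x$, and the extension is again rational. So the $s_{x,v}$ are rational formal sections of the $\LL_v^{-1}$, and they form a regular system of equations for $T_x$. Consider the generalized fraction
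\begin{equation}\label{fraction} \Big[\,s_{x,w}^{-2}\bigwedge_u\frac{\partial_us_{x,u}}{s_{x,u}}\,\Big]. \end{equation}
A change of trivialization of $\LL_u$ adds a term with no pole along $s_{x,u}=0$, which is zero in local cohomology. Thus \eqref{fraction} is a closed rational global section of $\mathcal H^r_{T_x}(\CC^{r-1})$. The sheaves $\mathcal H^i_{T_x}(\CC^a)$ vanish for $i\neq r$, so it defines a class in $\HH_{T_x}^{2r-1}(X/\Qb,\CC)$.

By the Poincar\'e lemma, the analytic complex $\CC$ resolves the sheaf of sections of $\LL_w^2$ that are constant in the directions $u$. Its local cohomology sheaves along $T_x$ vanish below degree $2(r-1)+1$. We may therefore compare the two classes locally. Locally, the other vectors in the orbit contribute pairs whose primitives extend smoothly. It remains to compare \eqref{fraction} with $(\varphi_x,\gamma_x)$ on $\D$.

Cohomology with supports in $\D_x$ is computed by the \v Cech-Dolbeault complex
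\[ \bigoplus_{I\subset S}A\big(\{s_{x,v}\neq0\text{ for all }v\in I\}\big)[-|I|]. \]
Let $C(y)$ be the product over $v\in S$ of the cocycles $(\varphi_{x,v},\gamma_{x,v})$. By \eqref{polar}, it represents \eqref{fraction} up to sign. Now $y_v\partial_{y_v}(\varphi_{x,v},\gamma_{x,v})$ is the coboundary of $(\psi_{x,v},0)$. Hence $a\partial_aC(ay)$ is the coboundary of a cochain $C'(ay)$ whose component at $I=\emptyset$ is $\psi_x(ay)$. Outside $\D_x$, both cochains decay exponentially as $a\to\infty$. Add to $C(y)$ the coboundary of the components with $I\neq\emptyset$ of $\int_1^\infty C'(ay)\,da/a$. The result is the cochain defined by $(\varphi_x,\gamma_x)$.
\end{proof}
\end{lemma}

Let $\MM$ be the space of holomorphic Hilbert modular forms of weight $\kappa$ for $\Gamma$. No condition at the cusps is needed, since $d\geq2$. By a \emph{relation} we mean a finitely supported family $\ell=(\ell_\xi)_{\xi\in K}$ of algebraic numbers such that the linear form
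\[ \ell\Big(\sum_\xi b_\xi q^\xi\Big)=\sum_\xi\ell_\xi b_\xi \]
vanishes on $\MM$. Given a relation, we fix a value of $y$ and put $\varphi_\ell=\sum\ell_\xi\varphi_\xi$ and $\gamma_\ell=\sum\ell_\xi\gamma_\xi$. Let $T$ be the union of the $T_\xi$ with $\ell_\xi\neq0$.

\begin{prop}\label{rationalclass} If $\ell$ is a relation, then $\varphi_\ell=D\beta_\ell$ for some $\beta_\ell\in A_{\mg}(X)$. The class of the closed form $\beta_\ell-\gamma_\ell$ on $X-T$ is in the image of $\HH^{2r-2}((X-T)/\Qb,\CC)$.
\begin{proof} The derivatives $\partial_{\overline\tau_v}\Theta$ are exact. By Lemmas~\ref{modular} and~\ref{continuity}, the class of $\Theta$ belongs to $\MM\otimes H^{2r-1}(A(X))$. It is killed by $\ell$, and Proposition~\ref{vanishing} provides $\beta_\ell$. Now compare the algebraic and analytic versions of the exact sequence
\[ \HH^{2r-2}(X,\CC)\to\HH^{2r-2}(X-T,\CC)\to\HH^{2r-1}_T(X,\CC)\to\HH^{2r-1}(X,\CC). \]
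The boundary of $\beta_\ell-\gamma_\ell$ is $\pm(\varphi_\ell,\gamma_\ell)$. By Lemma~\ref{supports}, it comes from a rational class with supports. That class maps to zero in the last group, where algebraic and analytic cohomology agree. So it is the boundary of a rational class on $X-T$. The first group vanishes, so this rational class is represented by $\beta_\ell-\gamma_\ell$.
\end{proof}
\end{prop}

\section{Factorization of the de Rham structure}\label{sec:derham}
In this section we prove Theorem~2. We first restrict the classes of Proposition~\ref{rationalclass} to $Y$ and remove their poles. We then show that the resulting endomorphisms of $H$ span $\C\oh_w+\C\ope_w$, and that their coefficients do not depend on $B$.

\subsection{Restriction}\label{ssec:restriction}
For $v\in S$, the domain of $B_v=M_2(\R)$ is parametrized by
\[ z=\begin{pmatrix}z_1&-z_1z_2\\1&-z_2\end{pmatrix},\qquad\im z_1\im z_2>0, \]
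and $p$ is given by $(z_1,z_2)$. For $x=(x_{ij})\in M_2(\R)$ we have
\[ s_x=x_{21}z_1z_2+x_{22}z_1-x_{11}z_2-x_{12},\qquad R=\frac{|s_x|^2}{2\im z_1\im z_2}. \]
The zero locus of $s_x$ is the graph $z_1=xz_2$. The equivariant map $z^{\otimes2}\mapsto dz_1\wedge dz_2$ identifies $\LL_w^2$ with $\Omega_w^2$ on $Y$, and it is rational up to a constant. With this identification $\CC[-2]$ restricts to a subcomplex of the de Rham complex of $Y$, and $D$ becomes $d$.

For $x=(x',x'')$, the pullbacks of $\varphi_x$, $\psi_x$ and $\gamma_x$ to $Y$ are the corresponding forms for $x'$. Only vectors with $\nrd(x')\in1+\m$ occur. In particular $x'$ is invertible, and $\iota^{-1}(T)$ is a finite union of images of graphs, each of codimension $r$.

Let $x\in B^\times$ and $\xi=\nrd(x)$. Write $\partial=\partial_1+\partial_2$ on the factor $w$, and define
\begin{equation}\label{defmu} \varphi'_{x,w}=\overline\partial\big(e^{-t}(\partial_2-\partial_1)\log R\big),\qquad\mu_{x,w}=\frac{\psi_{x,w}}{4\pi y_w\xi_w}-\frac{\varphi'_{x,w}}{2\xi_w}. \end{equation}
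These $2$-forms are smooth, for the same reason as $\varphi_{x,u}$. Put $\mu_x=\mu_{x,w}\wedge\varphi_x^w$.

\begin{lemma}\label{nopoles} The form
\[ \Omega_\ell=\iota^*\beta_\ell-\sum_{x=(x',x'')\in W}\ell_{Q(x)}\,\phi(g^{-1}x)\,\mu_{x'} \]
is a smooth closed $2r$-form of moderate growth on $Y$. On $Y-\iota^{-1}(T)$ it is cohomologous to $\iota^*(\beta_\ell-\gamma_\ell)$.
\begin{proof} Take $x\in B^\times$ and work on the factor $w$. Write $s=s_x$ and $\partial_i\log R=A_i\,dz_i$. We have
\[ A_1=-\frac{s(\overline z_1,z_2)}{(z_1-\overline z_1)s},\qquad A_2=-\frac{s(z_1,\overline z_2)}{(z_2-\overline z_2)s},\qquad|s(z_1,\overline z_2)|^2=|s|^2+4\xi_w\im z_1\im z_2. \]
It follows that $A_1A_2=-(\xi_w+R/2)s^{-2}$. Also $\partial A_2/\partial z_1=\partial A_1/\partial z_2=\xi_ws^{-2}$. Put $\sigma=(2\xi_w)^{-1}e^{-t}(A_2\,dz_2-A_1\,dz_1)$. Then
\[ \partial\sigma=e^{-t}\Big(1+t+\frac{tR}{2\xi_w}\Big)\frac{dz_1\wedge dz_2}{s^2}=\gamma_{x,w}-\frac{\psi_{x,w}}{4\pi y_w\xi_w}, \]
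so that $\mu_{x,w}=\gamma_{x,w}-d\sigma$. This gives $d\mu_x=\varphi_x$, and also
\[ \sum_vy_v\partial_{y_v}\mu_x=\psi_x+d\nu_x,\qquad\text{where }\nu_x=\mu_{x,w}\wedge\psi_x^w-(y_w\partial_{y_w}\sigma)\wedge\varphi_x^w. \]
Integrating along the ray through $y$, we find that $\gamma_x-\mu_x=d\int_1^\infty\nu_x(ay)\,da/a$ outside the graph of $x$. We now sum these identities. The factors $\xi_w^{-1}$ do not affect convergence or moderate growth, because $|\xi_w|^{-1}\leq\prod_{v\neq w}|\xi_v|$ for a nonzero integer $\xi$.
\end{proof}
\end{lemma}

For $m,m'\in H$, put $\alpha(m,m')=p^*\big((m\otimes\vv)\boxtimes(m'\otimes\vv')\big)$. A class $\Omega\in H^{2r}(Y,\C)$ defines an endomorphism $\mathsf E(\Omega)$ of $H$ by
\[ \langle\mathsf E(\Omega)m,m'\rangle=\int_Y\Omega\wedge\alpha(m,m'). \]

\begin{lemma}\label{endo} There is a constant $c\in\C^\times$, independent of $\ell$, such that the sum of $c\,\mathsf E(\Omega_\ell)$ and a suitable scalar preserves $H_{\dR}$.
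\begin{proof} By Proposition~\ref{rationalclass} and Lemma~\ref{nopoles}, a fixed nonzero multiple of $\Omega_\ell$ has rational de Rham class on $Y-\iota^{-1}(T)$. By the localization sequence, its class on $Y$ is a rational class plus a complex linear combination of the classes of the components of $\iota^{-1}(T)$. If $\Omega$ is rational, then $\pi^{-2r}\mathsf E(\Omega)$ preserves $H_{\dR}$, by \eqref{pol}.

It remains to see that a component $T_0$ of $\iota^{-1}(T)$ acts by a scalar. The integral of $\alpha(m,m')$ over $T_0$ is a multiple of the integral of $(m\otimes g_1\vv)\wedge(m'\otimes g_2\vv')$ over one connected component of some $Z_{J'}$, with $g_1,g_2\in G(\A_f)$. The characteristic function of that component is a linear combination of characters $\chi\circ\nrd$. Since $\Pi$ has no complex multiplication, only $\chi=1$ contributes. So the integral is proportional to $\langle m,m'\rangle$.
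\end{proof}
\end{lemma}

\subsection{Theta integrals}\label{ssec:unfold}
For $\xi\in1+\m$, let $\lambda(\xi)\in\Qb$ be the eigenvalue on $\Pi$ of the Hecke operator $T(\xi\Or)$. Put $\lambda(\xi)=0$ for all other $\xi\in K$. Let $K_+$ be the set of totally positive elements of $K$, and let $K_-$ be the set of elements that are negative at $w$ and positive at every other real place. The following computation is a case of the theta correspondence of Shimizu (\cite{shimizu}).

\begin{prop}\label{unfold} There are nonzero constants $C$ and $c_0$ such that, for all $\xi\in K^\times$ and $\alpha=\alpha(m,m')$,
\begin{align*} \int_Y\sum_{\nrd x=\xi}\phi_B(g^{-1}x)\,\varphi'_{x,w}\wedge\varphi_x^w\wedge\alpha&=C\,1_{K_+}(\xi)\,\lambda(\xi)\,\langle\oh_wm,m'\rangle,\\
\int_Y\sum_{\nrd x=\xi}\phi_B(g^{-1}x)\,\psi_{x,w}\wedge\varphi_x^w\wedge\alpha&=Cc_0\,1_{K_-}(\xi)\,\lambda(\xi)\,y_we^{4\pi\xi_wy_w}\,\langle\ope_wm,m'\rangle. \end{align*}
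The constant $c_0$ does not depend on $B$.
\begin{proof} Both sides vanish if $\xi$ is negative at a real place outside $S$. Otherwise $\xi=\nrd(x_0)$ for some $x_0\in B$. The elements of norm $\xi$ form one orbit of $\SO(B)(K)$, and the stabilizer of $x_0$ is the group of pairs $(h,x_0^{-1}hx_0)$, a copy of $G$. Let $f_1,f_2\in\Pi^B$, and let $\Phi$ be a Schwartz function on $B(\A)$. Unfolding gives, up to a constant independent of $\xi$,
\[ \int_{\SO(B)(K)\backslash\SO(B)(\A)}\sum_{\nrd x=\xi}\Phi(g^{-1}x)f_1(g_1)f_2(g_2)\,dg=\int_{\substack{x\in B(\A)\\ \nrd x=\xi}}\Phi(x)\,(f_1,xf_2)\,dx. \]
Here $dx$ is the translate of a fixed Haar measure on the group of elements of norm one. The right side is a product of local integrals. The finite places contribute a nonzero constant times $\lambda(\xi)$, and the real places outside $S$ contribute nonzero constants.

At $v\in S$ we must integrate the value of a $2$-form at $(i,i)$ against a matrix coefficient of $\mathcal D$. The result is a bilinear form on $M$. We drop the index $v$, and put $x_+=s_x(i,-i)/2$ and $x_-=s_x(i,i)/2$. Then $\xi=|x_+|^2-|x_-|^2$ and $t=4\pi y|x_-|^2$. Up to a constant, the measure is
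\[ |\xi|^{-1}\,d|x_-|^2\;d\arg x_+\;d\arg x_-,\qquad|x_-|^2\geq\max(0,-\xi). \]
The coefficients $(\dd_\pm,x\dd_\mp)$ vanish for $\xi<0$. For $\xi>0$ they are constant multiples of $\xi x_+^{-2}$ and its conjugate. The coefficients $(\dd_\pm,x\dd_\pm)$ vanish for $\xi>0$. For $\xi<0$ they are constant multiples of $\xi x_-^{-2}$ and its conjugate. Only the components of the $2$-form with one differential in each variable contribute. The integrand is invariant under $\SO(2)\times\SO(2)$, so the phases cancel.

For $\varphi_{x,u}$ the relevant components are
\[ -te^{-t}\big(\overline A_1A_2\,d\overline z_1\wedge dz_2+\overline A_2A_1\,d\overline z_2\wedge dz_1\big), \]
and $t\overline A_1A_2=\pi yx_+^2$ at $(i,i)$. The local integral thus vanishes for $\xi<0$. For $\xi>0$ it pairs $\omega$ with $\overline\omega$, and its value is a nonzero multiple of $y\int_0^\infty e^{-4\pi ya}da$, which is constant. Exchange $z_1$ and $z_2$, and replace $x$ by its adjugate. This preserves $\varphi_{x,u}$, the orientation and the measure, while it exchanges two $1$-forms. So the bilinear form is alternating, and it equals $c_1\langle\,,\rangle$ with $c_1\neq0$.

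The form $\varphi'_{x,w}$ has the same components, with the sign of the second one changed. It therefore gives $c_1\langle\oh\,\cdot,\cdot\rangle$ for $\xi>0$, and zero for $\xi<0$.

Finally, $\psi_{x,w}$ is a constant multiple of $y^2\,\overline x_-^{\,2}e^{-t}dz_1\wedge dz_2$ at $(i,i)$. It pairs only with $(\overline\omega,\overline\omega)$, and only for $\xi<0$. The value is a nonzero multiple of $y^2\int_{|\xi|}^\infty e^{-4\pi ya}da$. So the bilinear form is $c_2\,ye^{4\pi\xi y}\langle\ope\,\cdot,\cdot\rangle$ with $c_2\neq0$. We take $c_0=c_2/c_1$.
\end{proof}
\end{prop}

\subsection{Eichler integrals}\label{ssec:eichler}
The series
\[ f_+=\sum_{\xi\in K_+}\lambda(\xi)q^\xi,\qquad f_-=\sum_{\xi\in K_-}\lambda(\xi)e^{4\pi\xi_wy_w}q^\xi \]
are cusp forms of weight two for a congruence subgroup. The first is holomorphic. The second is antiholomorphic in $\tau_w$ and holomorphic in the other variables. Indeed, they come from the vector of $\Pi_f$ that is spherical outside $\m$ and whose Kirillov function at $v\mid\m$ is the characteristic function of $1+\m\Or_v$. We form their primitives in the variable $\tau_w$, together with a theta series of weight $k$:
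\[ \tilde f_+=\sum_{\xi\in K_+}\frac{\lambda(\xi)}{2\xi_w}q^\xi,\qquad\tilde f_-=\sum_{\xi\in K_-}\frac{\lambda(\xi)}{4\pi\xi_w}e^{4\pi\xi_wy_w}q^\xi,\qquad\vartheta=\sum_{x''\in\Or^{2k}}q^{Q(x'')}. \]
We take $\Gamma$ so small that $f_+$, $f_-$ and $\vartheta$ are modular for it.

\begin{prop}\label{formula} There is a holomorphic function $F=\sum_\xi b_\xi q^\xi$, unique modulo $\MM$, such that $F+\vartheta\tilde f_-$ transforms under $\Gamma$ with weight $\kappa$. For every relation $\ell$,
\[ \mathsf E(\Omega_\ell)=C\big(\ell(\vartheta\tilde f_+)\,\oh_w+c_0\,\ell(F)\,\ope_w\big). \]
\begin{proof} Let $\alpha=\alpha(m,m')$, and put $c_\alpha=Cc_0\langle\ope_wm,m'\rangle$. The form $\alpha$ is closed and rapidly decreasing, so Lemma~\ref{continuity} applies to $\Lambda^0(\beta)=\int_Y\iota^*\beta\wedge\alpha$. Put $F_\alpha(\tau)=\Lambda(\Theta(\tau))$. This is a smooth function of weight $\kappa$ for $\Gamma$.

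The operator $\partial_{\overline\tau_v}$ acts on the coefficient of $q^\xi$ as $\frac i2\partial_{y_v}$. Thus $\partial_{\overline\tau_v}F_\alpha$ is computed by integrating the term of $\psi_x$ containing $\psi_{x,v}$ against $\alpha$. For $v=u$ this term has degree three in the direction $w$, where $\alpha$ has degree two, so the integral vanishes. For $v=w$, Proposition~\ref{unfold} gives
\[ \partial_{\overline\tau_w}F_\alpha=\tfrac i2\,c_\alpha\vartheta f_-=c_\alpha\,\partial_{\overline\tau_w}(\vartheta\tilde f_-). \]
Hence $F_\alpha-c_\alpha\vartheta\tilde f_-$ is holomorphic. Choosing $\alpha$ with $c_\alpha\neq0$ proves that $F$ exists, and its uniqueness modulo $\MM$ is clear. For an arbitrary $\alpha$, we obtain $F_\alpha-c_\alpha(F+\vartheta\tilde f_-)\in\MM$.

We apply $\ell$ to non-holomorphic series by evaluating their coefficients at the fixed value of $y$. Then
\[ \int_Y\iota^*\beta_\ell\wedge\alpha=\Lambda(\varphi_\ell)=\ell(F_\alpha)=c_\alpha\ell(F)+c_\alpha\ell(\vartheta\tilde f_-). \]
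On the other hand, \eqref{defmu} and Proposition~\ref{unfold} give
\[ \int_Y\sum_x\ell_{Q(x)}\phi(g^{-1}x)\mu_{x'}\wedge\alpha=c_\alpha\ell(\vartheta\tilde f_-)-C\,\ell(\vartheta\tilde f_+)\langle\oh_wm,m'\rangle. \]
Subtracting the second identity from the first proves the formula.
\end{proof}
\end{prop}

\begin{lemma}\label{span} As $\ell$ runs through the relations, the vectors $(\ell(\vartheta\tilde f_+),\ell(F))$ span $\C^2$.
\begin{proof} The space $\MM$ is finite-dimensional and has a basis with algebraic Fourier coefficients (\cite{shimura78}, \S1). So a $q$-series killed by all relations lies in $\MM$. We must therefore show that $a\vartheta\tilde f_++bF\in\MM$ implies $a=b=0$.

Under this assumption, $P=a\tilde f_+-b\tilde f_-$ transforms under $\Gamma$ with weight $0$ at $w$ and weight $2$ at the other places. It is harmonic in $\tau_w$ and holomorphic in the other variables. Its differential in the direction $w$ is a linear combination of $f_+d\tau_w$ and $f_-d\overline\tau_w$. At any cusp, the nonconstant Fourier coefficients of $P$ are thus those of cusp forms, divided by $\xi_w$. The constant term is independent of $y$. It vanishes because the weight is not parallel, so that a subgroup of finite index in $\Or^\times$ multiplies it by a nontrivial character. It follows that the invariant function $|P|\prod_{v\neq w}y_v$ tends to zero at the cusps, and attains its maximum. Through a point where it does, let $\tau_w$ vary alone. The maximum principle shows that $P$ is constant there, and letting $y_w\to\infty$ shows that the constant is zero. Hence $P=0$.

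Since $\lambda(1)=1$, we get $a=0$. To get $b=0$ we need $f_-\neq0$. The ideals $\xi\Or$ with $\xi\in K_-\cap(1+\m)$ are the integral ideals in one narrow ray class modulo $\m$. The function $L(s,\Pi\times\Pi\otimes\chi)$ has a pole at $s=1$ for $\chi=1$, and for no other ray class character. By orthogonality of characters, the Dirichlet series formed with the squares of the Hecke eigenvalues in this class has a pole. So these eigenvalues are not all zero.
\end{proof}
\end{lemma}

\subsection{Proof of Theorem 2}
Choose relations $\ell_1,\ell_2$ for which the vectors of Lemma~\ref{span} are independent, and then choose the level of $X$ as in Subsection~\ref{ssec:rationality}. Put
\[ \mathsf A_i=\ell_i(\vartheta\tilde f_+)\,\oh+c_0\,\ell_i(F)\,\ope\qquad(i=1,2). \]
By Lemma~\ref{endo} and Proposition~\ref{formula}, $cC\mathsf A_{i,w}$ plus a scalar preserves $H_{\dR}$. Taking the trace shows that the scalar is algebraic, so $cC\mathsf A_{i,w}$ itself preserves $H_{\dR}$. Its eigenvalues $\pm cC\ell_i(\vartheta\tilde f_+)$ are then algebraic. The numbers $\ell_i(\vartheta\tilde f_+)$ are algebraic and not both zero, so $cC\in\Qb^\times$. Thus $\mathsf A_{1,w}$ and $\mathsf A_{2,w}$ preserve $H_{\dR}$. Since $\mathsf A_1$ and $\mathsf A_2$ span $\C\oh+\C\ope$,
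\[ \mathfrak b_w:=\{\mathsf A\in\C\oh+\C\ope:\mathsf A_wH_{\dR}\subset H_{\dR}\}=\Qb\mathsf A_1+\Qb\mathsf A_2. \]

For two admissible algebras split at $w$, we can use the same $\m$ and the same $\Gamma$. The series $\vartheta\tilde f_+$, the class of $F$ modulo $\MM$ and the constant $c_0$ are then the same for both. So $\mathfrak b_w$ does not depend on $B$.

The coefficients of $\oh$ in the $\mathsf A_i$ are algebraic. Hence $\mathfrak b_w$ has a basis of the form $\oh+a_w\ope$, $b_w\ope$, with $b_w\neq0$. Put
\[ \eta_w=b_w^{-1}\big(\overline\omega-\tfrac12a_w\omega\big). \]
The first basis element acts on $\eta_w$ by $-1$, and the second sends $\eta_w$ to $\omega$. Now let $w$ vary in $S$. The joint $(-1)$-eigenspace of the operators $\oh_w+a_w\ope_w$ is a line that is rational for $H_{\dR}$. So $t_B\bigotimes_w\eta_w\in H_{\dR}$ for some $t_B\in\C^\times$. Applying the products of the operators $b_w\ope_w$ to this vector yields a basis of $H_{\dR}$ of the asserted form.\qed

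\section{Period relations}\label{sec:relations}
In this section we factor the Betti structure and deduce Theorems~1 and~3. We assume that $d$ is odd or that $\Pi$ is square-integrable at a finite place. The first subsection uses a known method, the comparison of toric periods through Waldspurger's formula (compare \cite{gm}, and see \cite{yoshida2} for related results). We include the argument because we need the statement for every $B$ and every choice of signs.

\subsection{Toric periods}
For $\epsilon\in\{\pm1\}^S$, the vector $\omega^\epsilon=\bigotimes_{v\in S}(\omega+\epsilon_v\overline\omega)$ spans a joint eigenspace of the $\oF_v$. So there are constants $c_B(\epsilon)\in\C^\times$ with
\[ H_{\Be}=\bigoplus_\epsilon\Qb\,c_B(\epsilon)^{-1}\omega^\epsilon, \]
and \eqref{pol} gives
\begin{equation}\label{cc} c_B(\epsilon)c_B(-\epsilon)\sim\pi^r. \end{equation}
We recall a theorem of Shimura (\cite{shimura78}, Theorem 4.3, whose nonvanishing hypothesis in weight two holds by \cite{rohrlich}). There are constants $U(\varsigma)\in\C^\times$, for $\varsigma\in\{\pm1\}^\Sigma$, such that
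\begin{equation}\label{shimura} L(\tfrac12,\Pi\otimes\chi)\in\Qb\,U(\varsigma),\qquad U(\varsigma)U(-\varsigma)\sim\pi^{-d}L(1,\Pi,\Ad), \end{equation}
for every Hecke character $\chi$ of finite order with archimedean signs $\varsigma$.

\begin{prop}\label{toric} For all $\epsilon\in\{\pm1\}^S$ and $\delta\in\{\pm1\}^{\Sigma-S}$,
\[ \frac{c_B(\epsilon)}{c_B(-\epsilon)}\sim\frac{U(\epsilon,\delta)}{U(-\epsilon,\delta)}. \]
\begin{proof} For a character $\chi$ of $K_v^\times$ with $\chi^2=1$, put $\varrho_v(\chi)=\chi(-1)\varepsilon(\Pi_v\otimes\chi)/\varepsilon(\Pi_v)$, where $\varepsilon$ is the central root number. This sign is $1$ for principal series, and it is $\chi(-1)$ at real places. It takes both values when $\Pi_v$ is square-integrable (\cite{wald2}). For a global quadratic character, $\varepsilon(\Pi\otimes\chi)=\varepsilon(\Pi)\prod_v\varrho_v(\chi_v)$.

We look for distinct quadratic characters $\chi_1,\chi_2$, with archimedean signs $(\epsilon,\delta)$ and $(\epsilon,-\delta)$, such that $L(\frac12,\Pi\otimes\chi_i)\neq0$ and
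\begin{equation}\label{local} \varrho_v(\chi_{1,v})\varrho_v(\chi_{2,v})=-1\quad\text{if and only if}\quad B_v\text{ is ramified}. \end{equation}
If $\Pi$ is square-integrable at a finite place, we choose the component of $\chi_1$ there so that $\varepsilon(\Pi\otimes\chi_1)=1$. If not, then $d$ is odd and $B$ is split at all finite places, so $r$ is odd. We then arrange $\varepsilon(\Pi\otimes\chi_1)=1$ by replacing $\epsilon$ with $-\epsilon$ if necessary, which does not change the assertion. Next we choose local components of $\chi_2$ satisfying \eqref{local}. Since $B$ ramifies at an even number of places, $\varepsilon(\Pi\otimes\chi_2)=1$ as well. By \cite{fh}, Theorem B, infinitely many quadratic characters with either set of prescribed local components have nonzero central value. This gives $\chi_1$ and $\chi_2$.

Let $K'/K$ be the quadratic extension with character $\chi_1\chi_2$. It is real above $S$ and complex above $\Sigma-S$, and it embeds in $B$ by \eqref{local}. Let $\mathsf T=K'^\times/K^\times\subset G$ and $\chi=\chi_1\circ N_{K'/K}$. Choose $g_\infty$ such that $g_\infty^{-1}\mathsf Tg_\infty$ is diagonal at the places in $S$. We give $\mathsf T(\A)$ the product of the measures $da/|a|$ at these places, the probability measures at the other real places, and the measures with volume one on the maximal compact subgroups at finite places. Put $\dd^\epsilon=\bigotimes_v(\dd_++\epsilon_v\dd_-)$ and
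\[ \mathcal P(\vv)=\int_{\mathsf T(K)\backslash\mathsf T(\A)}\chi(a)\,(\dd^\epsilon\otimes\vv)(ag_\infty)\,da. \]
This is an algebraic linear combination of integrals of $\omega^\epsilon\otimes\vv$ over compact tori of dimension $r$. Hence $\mathcal P(\vv)\in\Qb\,c_B(\epsilon)$ for rational $\vv$.

By the class number formula, the Tamagawa measure on $\mathsf T(\A)$ is $c_{\mathsf T}$ times ours, with $c_{\mathsf T}\sim\pi^{d-r}L(1,\chi_1\chi_2)^{-1}$. Waldspurger's formula (\cite{wald1}, Proposition 7) says that, up to a nonzero algebraic factor, $\mathcal P(\vv_1)\mathcal P(\vv_2)$ equals
\[ \frac{\zeta_K(2)\,L(\frac12,\Pi\otimes\chi_1)L(\frac12,\Pi\otimes\chi_2)}{c_{\mathsf T}\,L(1,\chi_1\chi_2)\,L(1,\Pi,\Ad)} \]
times finitely many local integrals of matrix coefficients against $\chi$. At $v\in S$ the local integral is $4\int_0^\infty4(1+a)^{-2}da=16$, and at the other real places it is $1$. At finite places it is algebraic for rational vectors. It is nonzero for suitable vectors, since \eqref{local} is the criterion of Tunnell and Saito (\cite{tunnell}, \cite{saito}). As $\zeta_K(2)\sim\pi^{2d}$, we obtain from \eqref{shimura}
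\[ c_B(\epsilon)^2\sim\pi^{d+r}\,\frac{U(\epsilon,\delta)U(\epsilon,-\delta)}{L(1,\Pi,\Ad)}\sim\pi^r\,\frac{U(\epsilon,\delta)}{U(-\epsilon,\delta)}. \]
Dividing by \eqref{cc} gives the result.
\end{proof}
\end{prop}

\subsection{Proof of Theorem 1}
With the normalizations of Subsection~\ref{ssec:harm}, both sides of the asserted isomorphism are $M^{\otimes S}$. We show that the identity map has the required properties. It clearly respects Hodge decompositions.

Pass from $(\epsilon,\delta)$ to $(-\epsilon,\delta)$ by changing one sign at a time, and apply Proposition~\ref{toric} to $B$ and to each $B_w$. This gives
\[ \frac{c_B(\epsilon)}{c_B(-\epsilon)}\sim\prod_{w\in S}\frac{c_{B_w}(\epsilon_w)}{c_{B_w}(-\epsilon_w)}. \]
Multiplying by \eqref{cc} and taking square roots, we find $c_B(\epsilon)\sim\prod_wc_{B_w}(\epsilon_w)$. So the Betti structures agree. By Theorem~2, the two de Rham structures differ by a scalar $t\in\C^\times$. By \eqref{pol}, the form $\langle\,,\rangle$ takes algebraic values on both. Hence $t^2\in\Qb$, and the de Rham structures agree as well.\qed

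\begin{rem} The line $\C\,\omega^{\otimes S}$ is the last step of the Hodge filtration. By Theorem~1, its rational generator is the tensor product of the rational holomorphic differentials on the Shimura curves. Pairing this vector with its image under $\prod_w\oF_w$ recovers the factorization of the quadratic period in \cite{harrisunitary}, which is the relation used in \cite{guerberoff}, \S5.4. Its Betti coordinates give the relations among periods of the first kind considered in \cite{oda2} and \cite{yoshida2}. These relations involve only one of the $2^r$ columns of the period matrix.
\end{rem}

\subsection{De Rham-Betti classes}
Complex vector spaces with two $\Qb$-structures form a Tannakian category over $\Qb$. We use the following results of Kreutz, Shen and Vial (\cite{ksv}, \S2.4 and Theorem 1). The Tannakian group of any object is connected. For an abelian variety over $\Qb$, the object $H^1$ is semisimple, and morphisms between such objects are $\Qb$-linear combinations of homomorphisms of abelian varieties. The statements on abelian varieties rest on the analytic subgroup theorem (\cite{wustholz}).

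\begin{proof}[Proof of Theorem 3] Consider one factor of $Z$. The one-dimensional automorphic representations contribute the classes generated by connected components and by the Chern classes of the bundles $\Omega_v^1$. These span a sum of Tate objects. The rest of the cohomology is a sum of copies of objects $H(\Pi,B)$. By the assumption on the level, each such $\Pi$ is a twist of the Steinberg representation at some finite place. In particular it has no complex multiplication, and Theorem~1 applies. (For $K=\Q$ the factor is a curve, and there is nothing to apply.)

By the K\"unneth formula, $H^n(Z)$ is therefore a sum of Tate twists of tensor products of objects $M_1,\dots,M_l$ of the form $H(\Pi,B_w)$, compatibly with Hodge decompositions. Each $M_i$ is a summand of the $H^1$ of a Jacobian, and $\det M_i$ is the Tate object $\Qb(-1)$. Isomorphisms between the $M_i$ respect Hodge decompositions, so we may assume that the $M_i$ are pairwise non-isomorphic. Let $\mathcal G$ be the Tannakian group of $\Qb(-1)\oplus\bigoplus_iM_i$. It is connected and reductive, and it acts nontrivially on $\Qb(-1)$ because $\pi$ is transcendental.

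An endomorphism of $M_i$ comes from endomorphisms of the Jacobian. It therefore commutes with an open subgroup of the Galois group on the $\ell$-adic realization. For a form without complex multiplication, open subgroups act irreducibly (see \cite{dimitrov}, \S3), so the endomorphism is scalar. Thus $M_i$ is simple, and $\mathcal G$ maps onto $\GL(M_i)$.

Suppose that the derived group of $\mathcal G$ is smaller than $\prod_i\SL(M_i)$. By Goursat's lemma for its Lie algebra, $M_{i'}\cong M_i\otimes\chi$ for some $i\neq i'$ and some character $\chi$ of $\mathcal G$. Taking determinants gives $\chi^2=1$, and then $\chi=1$ by connectedness. This contradicts our choice of the $M_i$. So $\mathcal G$ is the group of all tuples whose determinants equal the action on $\Qb(-1)$. Over $\C$ this group contains the two cocharacters that define the Hodge decomposition. A class as in the theorem is a vector of $H^n(Z)(j)$ fixed by $\mathcal G$, so it has type $(j,j)$ in $H^n(Z)$.
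\end{proof}

\end{document}
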